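# The Benjamini–Hochberg Procedure and Arbitrarily Correlated Gaussian Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Benjamini–Hochberg (BH) procedure is the standard method for controlling the false discovery rate (FDR), and it is routinely applied to correlated Gaussian statistics. Its classical guarantee, however, needs a positive dependence condition that such statistics can violate. Without that condition, the general bound loses a factor $\log m$ for $m$ tests. We remove this dependence on $m$. Using a concentration condition and a decoupling condition, we prove that BH at level $\alpha\le 1/e$, applied to two-sided Gaussian tests, has FDR at most $e\alpha\log(1/\alpha)$ for every $m$, mean and covariance. When the non-null variances are unrestricted, this is asymptotically sharp up to the factor $e$. We also prove that the Simes test has size at most $e\alpha$ under every Gaussian correlation. Weak dependence alone gives no such guarantee: under geometric $\beta$-mixing, the level must shrink like $1/\log\log m$.

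## 1. Introduction

Given $p$-values $p_1,\dots,p_m$ and a level $\alpha\in(0,1)$, the procedure of Benjamini and Hochberg (1995) runs in three steps: (a) sort the $p$-values; (b) find the largest $R$ with $p_{(R)}\le \alpha R/m$, taking $R=0$ if there is none; and (c) reject the hypotheses with the $R$ smallest $p$-values. Suppose $m_0=\pi_0m$ hypotheses are true and $V$ of them are rejected. The false discovery proportion is $\mathrm{FDP}=V/\max\{R,1\}$, and the FDR is its mean.

If the $p$-values are independent, or have positive regression dependence (PRDS), then

$$\mathrm{FDR}\le\pi_0\alpha. \tag{1}$$

Under the same conditions, the sorted null $p$-values $p^0_{(k)}$ satisfy the inequality of Simes (1986),

$$\mathbb P\big[p^0_{(k)}\le\alpha k/m_0\text{ for some }k\big]\le\alpha. \tag{2}$$

Under arbitrary dependence, both bounds must be multiplied by a harmonic number, which can be as large as $H_m=\sum_{k\le m}1/k\approx\log m$.

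Two-sided tests of correlated Gaussian means are not PRDS in general. It was long conjectured that (1) holds for them anyway, until Dobriban (2026) gave a counterexample. Lei (2026) then showed that the FDR can be of order $\alpha\sqrt{\log(1/\alpha)}$. This leaves a basic question: does BH have any guarantee that is uniform over the number of tests and the correlation matrix? The bound $\alpha H_m$ allows the FDR to approach one at every fixed level.

We show that it does have one. For every $m$, every Gaussian law and every $\alpha\le1/e$,

$$\mathrm{FDR}\le e\,\alpha\log(1/\alpha).$$

The procedure is unchanged and uses no information about the covariance.

The approach resembles the analysis of split conformal prediction by Oliveira, Orenstein, Ramos and Romano (2024). They observed that a rule with a data-dependent threshold can remain valid without the symmetry under which it was derived. Two properties suffice: concentration at thresholds fixed in advance, and decoupling of one observation from the data that chose the threshold. Their decoupling is in total variation, which is impossible for strongly correlated Gaussians. We use a one-sided form that is required only of convex events. To apply it, we dominate the BH threshold by an auxiliary threshold defined through convex events.

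The paper makes four contributions:

- It gives two conditions under which (2) holds up to a constant, and (1) holds up to a factor of order $\log(1/\alpha)$.
- It verifies them for Gaussian statistics with any covariance, and gives a Gaussian example matching the FDR bound up to a factor $e+o(1)$.
- It extends the bounds to one-sided, chi-square and pooled-variance $t$ tests, and to familywise error control.
- It determines the order of the correction needed under geometric $\beta$-mixing, which is unbounded in $m$.

All proofs appear in the appendices.

## 2. Related Works

Sarkar (1998) and Benjamini and Yekutieli (2001) established (2) and (1) under positive dependence. For absolute values of Gaussians, such conditions are known only for special covariances (Karlin and Rinott, 1981). The harmonic corrections are due to Hommel (1983) and Benjamini and Yekutieli (2001), and they cannot be improved for general $p$-values (Guo and Rao, 2008). Reiner-Benaim (2007) gave evidence for (1) in the two-sided Gaussian case. Fithian and Lei (2022) obtain exact control by modifying BH when the covariance is known.

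The closest work is Lei (2026). For unit-variance Gaussians, it proves a worst-case lower bound of order $\alpha\sqrt{\log(1/\alpha)}$, and an upper bound of that order for one-factor models. Su (2018) showed how a Simes bound for the nulls implies an FDR bound, and Chi, Ramdas and Wang (2025) used this under negative dependence. For weak dependence, there are asymptotic guarantees (Storey, Taylor and Siegmund, 2004) and counterexamples (Gontscharuk and Finner, 2013). Nguyen and Fithian (2025) study dependency graphs.

We know of no earlier bound for BH or the Simes test that is uniform over both $m$ and all Gaussian covariances. Our proof combines three existing tools:

- the telescoping argument of Benjamini and Yekutieli (2001);
- the majorization of an indicator by a hinge function, as in Pinelis (1998) and Bentkus (2004);
- the inequality of Anderson (1955), used for simultaneous inference by Šidák (1967).

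The new step is to apply the telescoping argument to a sum of hinge functions, for which Anderson's inequality supplies the required monotonicity.

## 3. Theoretical Results

Label the true nulls $1,\dots,m_0$ and assume $m_0\ge1$, since otherwise the FDR is zero. Each null has a statistic $T_i\ge0$ with tail function $\bar F_i(x)=\mathbb P[T_i>x]$. We assume $\bar F_i$ is continuous and strictly decreasing on $[0,\infty)$, with $\bar F_i(0)=1$. Set

$$p_i=\bar F_i(T_i),\qquad \tau_i(u)=\bar F_i^{-1}(u),\qquad T=(T_1,\dots,T_{m_0}).$$

The non-null $p$-values are arbitrary and may depend on $T$ in any way.

A procedure making $R$ rejections is *self-consistent at level $\alpha$* if each rejected $p$-value is at most $\alpha R/m$ (Blanchard and Roquain, 2008). BH is self-consistent. A set $D\subset[0,\infty)^{m_0}$ is a *lower set* if $y\in D$ and $0\le x\le y$ coordinatewise imply $x\in D$. We write $\bar\Phi$ for the standard normal tail function.

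### 3.1 Simes and FDR Guarantees

The first assumption is concentration of each statistic near a fixed threshold. Suppose there are a constant $\kappa$ and nonincreasing functions $c_i:(0,1)\to\mathbb R$, with $c_i(u)<\tau_i(u)$, such that

$$\mathbb E\left[\frac{(T_i-c_i(u))_+}{\tau_i(u)-c_i(u)}\right]\le\kappa u\qquad\text{for all }u\in(0,1). \tag{3}$$

The quantity inside the expectation is a convex majorant of $\mathbf 1\{p_i\le u\}$. Thus (3) says that convexifying this indicator costs at most a factor $\kappa\ge1$. The condition involves only the marginal laws.

The second assumption is decoupling. Suppose that, for every null $i$ and every convex Borel lower set $D$,

$$x\mapsto\mathbb P[T\in D\mid T_i=x]\quad\text{has a nonincreasing version.} \tag{4}$$

PRDS among the nulls asks this of all lower sets. Restricting it to convex ones is what admits arbitrary Gaussian correlation.

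**Theorem 1 (Simes inequality).** *If (3) and (4) hold, then for every $\gamma>0$,*

$$\mathbb P\big[p^0_{(k)}\le\gamma k/m_0\text{ for some }k\big]\le\kappa\gamma. \tag{5}$$

The passage from (5) to the FDR is the linking argument of Su (2018). We include its short proof.

**Theorem 2 (False discovery guarantees).** *Suppose (5) holds for all $\gamma>0$, and let $a=\kappa\pi_0\alpha\le1$. Every procedure that is self-consistent at level $\alpha$ satisfies*

$$\mathbb P[\mathrm{FDP}\ge y]\le a/y\quad\text{for }y\in(0,1],\qquad\mathrm{FDR}\le a\log(e/a).$$

### 3.2 Application to Gaussian Data

Let $X\sim N(\mu,\Sigma)$ in $\mathbb R^m$, where $\Sigma$ may be singular. The $i$th null hypothesis is that $X_i\sim N(0,1)$, and $p_i=2\bar\Phi(|X_i|)$. This includes the usual model, in which all variances equal one and the nulls are $\mu_i=0$.

**Theorem 3 (Simes and FDR bounds: Gaussian data).** *For every $m$, $\mu$ and $\Sigma$, inequality (5) holds with $\kappa=e$. Consequently, BH at level $\alpha\le1/e$ satisfies*

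$$\mathrm{FDR}\le e\pi_0\alpha\log\frac1{\pi_0\alpha}\le e\alpha\log\frac1\alpha.$$

Let $\mathrm{FDR}^*(\alpha)$ be the supremum of the FDR of BH over $m$, $\mu$ and $\Sigma$. The logarithm in Theorem 3 is necessary.

**Theorem 4 (Lower bound: Gaussian data).** *For every integer $J\ge1$ with $(J+1)\alpha<1$,*

$$\mathrm{FDR}^*(\alpha)\ge\alpha H_J\,\big(1-(J+1)\alpha\big).$$

*Hence, as $\alpha\to0$,*

$$(1-o(1))\,\alpha\log(1/\alpha)\le\mathrm{FDR}^*(\alpha)\le e\,\alpha\log(1/\alpha).$$

The construction adapts the sharpness example of Su (2018), in which the non-null $p$-values are chosen after seeing the nulls. Here they must be generated by affine functions of the null statistics.

Our example uses non-null statistics with small variance. If all variances must equal one, Theorem 3 still applies, but we do not prove that it is sharp. In that submodel, a factor of order $\sqrt{\log(1/\alpha)}$ separates it from the lower bound of Lei (2026).

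### 3.3 Extensions to Other Statistics and Error Rates

The same conditions cover several other common tests.

**Theorem 5 (Chi-square, one-sided and $t$ tests).** *Inequality (5), and therefore Theorem 2, holds in each of the following cases.*

1. *The null statistics are $T_i=\|Z_i\|$, where the vectors $Z_i\sim N(0,I_{d_i})$ are jointly Gaussian with arbitrary cross-covariances. Here $\kappa=e$.*
2. *The null $p$-values are $\bar\Phi(X_i)$, where the $X_i$ are jointly Gaussian with unit variances and nonpositive means. Here $\kappa=2e$.*
3. *The null statistics are $T_i=|Z_i|/S$, where $Z$ is centered Gaussian with unit variances, $\nu S^2\sim\chi^2_\nu$ is independent of $Z$, and $\nu>1$. Here $\kappa=(1-1/\nu)^{-\nu}$.*

Inequality (5) also controls other error rates. Closed testing with Simes local tests makes a false rejection only if the Simes test rejects the intersection of the true nulls. Therefore the procedures of Hommel (1988) and Hochberg (1988), run at level $\delta/\kappa$, have familywise error rate at most $\delta$. The same correction validates the simultaneous FDP bounds that Goeman and Solari (2011) derive from the Simes test.

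### 3.4 Comparison with $\beta$-Mixing Data

Theorem 3 allows very strong dependence, so one might expect a similar bound for every weakly dependent sequence. This is false. Let $\beta(k)$ be the supremum over $j$ of the total variation distance between the joint law of $(p_i)_{i\le j}$ and $(p_i)_{i\ge j+k}$ and the product of their laws. In this subsection we assume only that $\mathbb P[p_i\le t]\le t$ for each null $i$.

**Theorem 6 (FDR bounds: $\beta$-mixing data).** *For every integer $b\ge1$, every procedure that is self-consistent at level $\alpha$ satisfies*

$$\mathrm{FDR}\le\alpha\big(\log(b/\alpha)+8\big)+\frac mb\,\beta(b).$$

*Conversely, if $b\le m/2$, there is a stationary sequence of uniform null $p$-values such that $\beta(k)\le2\alpha b/m$ for $1\le k<b$, $\beta(k)=0$ for $k\ge b$, and BH has $\mathrm{FDR}\ge1-b^{-\alpha}$.*

The upper bound follows the blocking strategy of Oliveira et al. (2024), with concentration at a geometric sequence of fixed thresholds. The lower bound is a moving-window version of the extremal constructions of Hommel (1983) and Guo and Rao (2008).

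## 4. Examples

The following examples are calculations from the model and the theorems, and involve no simulation.

*Example 1 (Why convexity is needed).* Let $X_1$ and $W$ be independent standard normals, and put $X_2=(X_1+W)/\sqrt2$ and $X_3=(X_1-W)/\sqrt2$. For $0\le x\le\sqrt2\,t$,

$$\mathbb P\big[\min\{|X_2|,|X_3|\}\le t\ \big|\ |X_1|=x\big]=\mathbb P\big[|W|\le x+\sqrt2\,t\big].$$

This increases with $x$, so the monotonicity in (4) fails for a nonconvex lower set. BH compares order statistics with thresholds, which produces events of exactly this kind.

*Example 2 (Corrected levels).* For two-sided Gaussian tests, Theorem 3 gives $\mathrm{FDR}\le0.1$ at $\alpha=0.0075$ and $\mathrm{FDR}\le0.05$ at $\alpha=0.0032$, for every $m$. These levels exceed the Benjamini–Yekutieli levels once $m$ is above roughly $3.5\times10^5$ and $3.5\times10^6$, respectively. For the Simes test the gain comes much sooner, since $e<H_m$ for all $m\ge9$.

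*Example 3 (Geometric mixing).* Consider all sequences with $\beta(k)\le e^{-k}$. Taking $b=\lceil\log(m/\alpha)\rceil$ in Theorem 6 gives

$$\mathrm{FDR}\le\alpha\big(\log\lceil\log(m/\alpha)\rceil+\log(1/\alpha)+9\big).$$

For $m\ge8$, the converse with $b=\lfloor\frac12\log m\rfloor$ gives a sequence in this class with $\mathrm{FDR}\ge1-b^{-\alpha}$. Thus the worst-case FDR tends to one at every fixed level. For a fixed target FDR, the largest valid level has exact order $1/\log\log m$.

## 5. Conclusion

BH retains an FDR guarantee under every Gaussian covariance, uniformly in the number of tests. Theorems 1 and 2 derive such guarantees from concentration and decoupling, and Theorem 3 verifies both conditions for Gaussian data. Theorem 4 shows that the worst-case FDR has order $\alpha\log(1/\alpha)$. Theorem 6 shows that fast mixing alone would not give a uniform bound.

Three questions remain. The first is the exact order when the non-null variances must equal one. The second is the best constant in (5) for two-sided Gaussian tests, which lies between $1$ and $e$. The third is whether a uniform bound holds for $t$-statistics with a separate variance estimate in each coordinate, a case that Theorem 5 does not cover.

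## Appendix A. Proofs of Section 3.1

**Proof of Theorem 1.** Since $\kappa\ge1$, we may assume $\gamma<1$. For $1\le k\le m_0$, put $u_k=\gamma k/m_0$ and

$$h_{i,k}(x)=\frac{(x-c_i(u_k))_+}{\tau_i(u_k)-c_i(u_k)}.$$

Each $h_{i,k}$ is nonnegative, nondecreasing and convex, and $h_{i,k}(T_i)\ge\mathbf 1\{p_i\le u_k\}$. Define

$$K=\max\Big\{1\le k\le m_0:\ \sum_{i=1}^{m_0}h_{i,k}(T_i)\ge k\Big\},$$

with $K=0$ if the set is empty. If $p^0_{(k)}\le u_k$, then $K\ge k$. So it suffices to prove $\mathbb P[K\ge1]\le\kappa\gamma$.

For $0\le k\le m_0$, we have $\{K\le k\}=\{T\in D_k\}$, where

$$D_k=\bigcap_{k<l\le m_0}\Big\{x\in[0,\infty)^{m_0}:\ \sum_ih_{i,l}(x_i)<l\Big\}.$$

Each $D_k$ is a convex lower set. By (4), we may take $\varphi_{i,k}(x)=\mathbb P[K\le k\mid T_i=x]$ to be nonincreasing.

Let $\lambda_{i,k}$ be the law of $T_i$ reweighted by $h_{i,k}/\mathbb E[h_{i,k}(T_i)]$. The normalizing constant lies in $[u_k,\kappa u_k]$ by (3). On $\{K=k\}$ we have $1\le k^{-1}\sum_ih_{i,k}(T_i)$. Hence, for $k\ge1$,

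$$\mathbb P[K=k]\le\sum_i\frac{\mathbb E[h_{i,k}(T_i)\mathbf 1\{K=k\}]}{k}\le\frac{\kappa\gamma}{m_0}\sum_i\int(\varphi_{i,k}-\varphi_{i,k-1})\,d\lambda_{i,k}. \tag{6}$$

The second inequality uses that each integral is nonnegative.

It remains to sum over $k$. For $k\ge2$, write $c=c_i(u_k)$ and $c'=c_i(u_{k-1})\ge c$. The density of $\lambda_{i,k-1}$ with respect to $\lambda_{i,k}$ is proportional to $(x-c')_+/(x-c)$, which is nondecreasing on $x>c$. A nondecreasing function and a nonincreasing function of one random variable have nonpositive covariance. Therefore

$$\int\varphi_{i,k-1}\,d\lambda_{i,k-1}\le\int\varphi_{i,k-1}\,d\lambda_{i,k}.$$

Set $s_{i,0}=0$ and $s_{i,k}=\int\varphi_{i,k}\,d\lambda_{i,k}$ for $k\ge1$. For every $k\ge1$, the integral in (6) is then at most $s_{i,k}-s_{i,k-1}$. Since $s_{i,m_0}=1$, summing gives

$$\mathbb P[K\ge1]\le\frac{\kappa\gamma}{m_0}\sum_is_{i,m_0}=\kappa\gamma.\qquad\blacksquare$$

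**Proof of Theorem 2.** If $\mathrm{FDP}\ge y>0$, then $V\ge1$ and $R\le V/y$. By self-consistency,

$$p^0_{(V)}\le\frac{\alpha R}m\le\frac{\pi_0\alpha}y\cdot\frac V{m_0}.$$

Applying (5) with $\gamma=\pi_0\alpha/y$ gives the tail bound. Then

$$\mathrm{FDR}\le\int_0^1\min\{1,a/y\}\,dy=a\log(e/a).\qquad\blacksquare$$

## Appendix B. Proofs of Section 3.2

We use two classical facts.

- The tail function of a log-concave density on $\mathbb R$ is log-concave (Prékopa, 1973).
- Let $W$ be a centered, possibly singular Gaussian vector, $C=-C$ a convex Borel set and $v$ a vector. Then $x\mapsto\mathbb P[W+xv\in C]$ is even and nonincreasing on $[0,\infty)$ (Anderson, 1955).

The next proposition is stated for vectors, so that it also covers chi-square tests.

**Proposition 7.** *Let $Z_i\sim N(0,I_{d_i})$, $i\le m_0$, be jointly Gaussian, and let $T_i=\|Z_i\|$. Then (3) holds with $\kappa=e$, and (4) holds.*

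**Proof.** The density of $T_i$ is proportional to $x^{d_i-1}e^{-x^2/2}\mathbf 1\{x>0\}$, which is log-concave. So $\psi(x)=-\log\mathbb P[T_i>x]$ is convex on $\mathbb R$. For $\tau=\tau_i(u)>0$, put $\rho=\psi'(\tau)>0$ and $c_i(u)=\tau-1/\rho$. Since $\psi'$ is nondecreasing, $c_i$ is nonincreasing in $u$.

The tangent to $\psi$ at $\tau$ gives $\mathbb P[T_i>x]\le ue^{-\rho(x-\tau)}$ for all real $x$. Thus

$$\mathbb E(T_i-c_i(u))_+\le u\int_{\tau-1/\rho}^\infty e^{-\rho(x-\tau)}\,dx=\frac{eu}\rho=eu\,(\tau-c_i(u)),$$

which is (3).

For (4), let $D$ be a convex lower set, and let $C=\{z:(\|z_1\|,\dots,\|z_{m_0}\|)\in D\}$. This set is symmetric. It is also convex, because norms are convex and $D$ is a convex lower set.

By Gaussian regression, $Z=BZ_i+W$, where $B=\mathrm{Cov}(Z,Z_i)$ and $W$ is centered Gaussian and independent of $Z_i$. Moreover, $Z_i=T_iU$, where $U$ is uniform on the unit sphere and independent of $T_i$. Hence

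$$\mathbb P[T\in D\mid T_i=x]=\mathbb P[W+xBU\in C].$$

Conditionally on $U$, this is nonincreasing in $x$ by Anderson's inequality. Averaging over $U$ proves (4). $\blacksquare$

**Proof of Theorem 3.** Apply Proposition 7 with $d_i=1$, followed by Theorems 1 and 2. For $a=e\pi_0\alpha$ we have $\log(e/a)=\log(1/(\pi_0\alpha))$. The last inequality holds because $x\log(1/x)$ increases on $(0,1/e]$. $\blacksquare$

**Proof of Theorem 4.** Fix $n\ge2$ and set

$$M=2n,\qquad m=(n+J-1)M,\qquad\theta=\frac\alpha{n+J-1}.$$

Define $t_1>\dots>t_m>0$ by $2\bar\Phi(t_k)=\alpha k/m=\theta k/M$. Let $N(k)=\#\{i:|X_i|\ge t_k\}$. The number of BH rejections is the largest $k$ with $N(k)\ge k$.

*The model.* Let $Z_1,\dots,Z_n$ be independent standard normals, and put $U_b=2\bar\Phi(|Z_b|)$. The null statistics consist of $M$ copies of each $Z_b$. The non-nulls form groups $l=2,\dots,J$, each of size $M$. For a parameter $\eta\in(0,1)$, group $l$ consists of

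$$t_{lM}+\eta\,\big(t_{(l-1)M}-sZ_b\big),\qquad b\le n,\quad s\in\{-1,1\}.$$

All these statistics are jointly Gaussian. For fixed $Z$ and all sufficiently small $\eta$, every member of group $l$ lies in $(t_{lM+1},t_{lM-1})$. Such a member is at least $t_{lM}$ exactly when $sZ_b\le t_{(l-1)M}$.

*The events.* For $b\le n$ and $1\le j\le J$, let $E_{b,j}$ be the event that both of the following hold:

- $(j-1)\theta<U_b<j\theta$;
- for every $1\le r\le n-1$, the $r$th smallest of $(U_{b'})_{b'\ne b}$ exceeds $(J+r)\theta$.

These events are disjoint. We have $J+r\le(J+1)r$ and $(n-1)\theta\le\alpha$. So inequality (2) for independent uniforms gives

$$\mathbb P[E_{b,j}]\ge\theta\big(1-(J+1)\alpha\big).$$

*The rejections.* We claim that $R=jM$ and $V=M$ on $E_{b,j}$, for all sufficiently small $\eta$.

First let $k>JM$, and let $r$ count the indices $b'\ne b$ with $U_{b'}\le\theta k/M$. Then $N(k)\le(J-1)M+(1+r)M=(J+r)M$. If $N(k)\ge k$, then $r\ge1$, and $r$ of these variables are at most $(J+r)\theta$. This contradicts $E_{b,j}$.

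Next let $jM\le k\le JM$, and put $l=\lfloor k/M\rfloor$. The only nulls counted by $N(k)$ are the copies of $Z_b$, and no group beyond $l$ is counted. Hence $N(k)\le lM$, so $N(k)\ge k$ requires $k=lM$.

If $k=lM$ with $l>j$, then $|Z_b|>t_{jM}\ge t_{(l-1)M}$. One member of group $l$ therefore falls below $t_{lM}$, and $N(k)<k$.

Finally let $k=jM$. If $j\ge2$, then $\max_{b'}|Z_{b'}|<t_{(j-1)M}$, so all of groups $2,\dots,j$ are counted. With the $M$ copies of $Z_b$, this gives $N(jM)=jM$. The same equality holds for $j=1$, and the claim follows.

*The bound.* By Fatou's lemma,

$$\liminf_{\eta\to0}\mathrm{FDR}\ge\sum_{b,j}\frac{\mathbb P[E_{b,j}]}j\ge n\theta H_J\big(1-(J+1)\alpha\big).$$

Letting $n\to\infty$ gives $n\theta\to\alpha$ and proves the first assertion. For the second, take $J=\lfloor1/(\alpha\log(1/\alpha))\rfloor$ and use Theorem 3. $\blacksquare$

The singular covariance in this example is inessential. Almost surely, no $|X_i|$ equals any $t_k$. Adding a small independent noise and renormalizing the nulls therefore changes the FDR by an arbitrarily small amount.

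## Appendix C. Proofs of Section 3.3

**Proof of Theorem 5.** Part 1 follows from Proposition 7 and Theorem 1.

For part 2, put $Z_i=X_i-\mathbb EX_i$. Then $\bar\Phi(X_i)\ge\bar\Phi(|Z_i|)$, which is half the two-sided $p$-value of $Z_i$. Apply Theorem 3 with $2\gamma$ in place of $\gamma$.

For part 3, we first verify (3). Let $\bar F$ be the tail function of $T_i$ and $g$ its density, so $g(x)\propto(\nu+x^2)^{-(\nu+1)/2}$ for $x>0$. The function $g(x)(\nu+x^2)/(\nu x)$ vanishes at infinity and has derivative $-g(x)(1+x^{-2})$. Consequently,

$$\bar F(x)\le g(x)\,\frac{\nu+x^2}{\nu x}\qquad(x>0).$$

Since $g'(x)=-(\nu+1)xg(x)/(\nu+x^2)$, this inequality is equivalent to $w''\ge0$, where $w=\bar F^{-1/\nu}$. Extended by the value $1$ on $(-\infty,0]$, the function $w$ is convex on $\mathbb R$.

For $\tau=\tau_i(u)$, put $\rho=\nu w'(\tau)/w(\tau)$ and $c=\tau-1/\rho$. Then

$$\frac{dc}{d\tau}=1-\frac1\nu+\frac{ww''}{\nu(w')^2}>0,$$

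so $c$ is nonincreasing in $u$. The tangent to $w$ at $\tau$ gives

$$\mathbb E(T_i-c)_+\le u\int_c^\infty\Big(1+\frac{\rho(x-\tau)}\nu\Big)^{-\nu}dx=\Big(1-\frac1\nu\Big)^{-\nu}u\,(\tau-c).$$

This proves (3).

To verify (4), let $Y=Z/S$, and write $Z=BZ_i+W$ as in Proposition 7. The joint density of $(Y_i,S)$ is proportional to $s^\nu e^{-(\nu+y^2)s^2/2}$. Hence $Q=(\nu+Y_i^2)S^2$ has law $\chi^2_{\nu+1}$ and is independent of $Y_i$. Also, $W$ is independent of $(Y_i,Q)$.

Let $\sigma(x)=\sqrt{\nu+x^2}$, and let $C$ be the symmetric convex set associated with $D$ in Proposition 7. By symmetry,

$$\mathbb P[T\in D\mid T_i=x]=\mathbb P\left[W+\sqrt Q\,\frac x{\sigma(x)}B\in\frac{\sqrt Q}{\sigma(x)}\,C\right].$$

As $x$ increases, $x/\sigma(x)$ increases and the set $C/\sigma(x)$ shrinks. Conditionally on $Q$, neither change can increase the probability; for the first, this is Anderson's inequality. Thus (4) holds, and Theorem 1 applies. $\blacksquare$

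## Appendix D. Proofs of Section 3.4

We use the coupling lemma of Berbee (1979). Let $A$ and $B$ be random vectors whose joint law is at total variation distance $\beta$ from the product of their laws. On an extended probability space, there is a copy $B^*$ of $B$, independent of $A$, with $\mathbb P[B^*\ne B]\le\beta$.

**Proof of Theorem 6.** *Upper bound.* Split $\{1,\dots,m\}$ into consecutive blocks of length $b$, the last possibly shorter. Apply the coupling lemma successively to the odd blocks and, separately, to the even blocks. This gives a sequence $p^*$ with the same law as $p$ on each block, in which blocks of the same parity are independent. Moreover,

$$\mathbb P[p^*\ne p]\le(m/b)\beta(b).$$

Let $N^*(r)$ count the nulls with $p_i^*\le\alpha r/m$. On $\{p^*=p\}$, self-consistency gives $\mathrm{FDP}\le\sup_{r\ge1}N^*(r)/r$. Each block contributes at most $b$ to $N^*(r)$. Treating the two parities separately,

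$$\mathbb EN^*(r)\le\alpha r,\qquad\mathrm{Var}\,N^*(r)\le2b\alpha r. \tag{7}$$

Put $r_0=\lceil b/\alpha\rceil$, and define the nonincreasing function

$$f(t)=\max_{1\le r\le r_0}\frac{\mathbf 1\{t\le\alpha r/m\}}r.$$

For each null $i$, we have $\mathbb Ef(p_i^*)\le\int_0^1f\le\alpha H_{r_0}/m$. Therefore

$$\mathbb E\max_{r\le r_0}\frac{N^*(r)}r\le\alpha H_{r_0}.$$

For larger $r$, put $r_j=2^jr_0$. If $r_j<r\le r_{j+1}$, monotonicity gives

$$\frac{N^*(r)}r\le2\alpha+\frac{\big(N^*(r_{j+1})-\mathbb EN^*(r_{j+1})\big)_+}{r_j}.$$

The positive part of a centered variable has mean at most half its standard deviation. By (7), the last term has mean at most $\sqrt{b\alpha/r_j}\le\alpha2^{-j/2}$. Summing over $j\ge0$,

$$\mathbb E\sup_{r\ge1}\frac{N^*(r)}r\le\alpha\Big(H_{r_0}+2+\frac1{1-2^{-1/2}}\Big)\le\alpha\big(\log(b/\alpha)+8\big).$$

Adding the probability that the coupling fails proves the upper bound.

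*Lower bound.* Independently for each $s\in\mathbb Z$ and $1\le k\le b$, activate the interval $\{s,\dots,s+k-1\}$ with probability $\alpha/(mk)$. Let $q_i$ be the smallest value of $\alpha k/m$ among the active intervals containing $i$, where $k$ is the interval's length. Put $q_i=1$ if there is no such interval.

For each length $k$, an active interval of that length contains $i$ with probability at most $\alpha/m$. So the distribution function $F$ of $q_i$ satisfies $F(t)\le t$ for $t\ge0$. With independent uniforms $U_i$, set

$$p_i=F(q_i-)+U_i\big(F(q_i)-F(q_i-)\big).$$

This sequence is stationary, has uniform marginals, and satisfies $p_i\le q_i$. Declare all hypotheses null.

The families $(p_i)_{i\le0}$ and $(p_i)_{i\ge k}$ share only the intervals containing both $0$ and $k$. There are none if $k\ge b$. Otherwise, the probability that one is active is at most $\alpha b/m$. Resampling these intervals independently for the second family makes the families independent and preserves their laws. It changes the pair with probability at most $2\alpha b/m$, which proves the bounds on $\beta(k)$.

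An active interval of length $k$ inside $\{1,\dots,m\}$ supplies $k$ $p$-values that are at most $\alpha k/m$. In that case BH makes a rejection and $\mathrm{FDP}=1$. The probability that there is no such interval is at most

$$\exp\Big(-\sum_{k=1}^b(m-k+1)\frac\alpha{mk}\Big)\le\exp\big(-\alpha(H_b-b/m)\big)\le b^{-\alpha},$$

because $H_b\ge\log b+1/2$ and $b\le m/2$. $\blacksquare$
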